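\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\head}[1]{\par\bigskip\noindent\textbf{#1}\ }

\begin{document}

\title{A nonrational homogeneous space $G/H$ with connected stabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a connected closed subgroup of a connected complex linear algebraic group $G$. We show that the variety $G/H$ need not be rational, or even retract rational: the group $Sp_8\times (Spin_9)^{10}$ has a semisimple subgroup $H$ of type $A_1^{15}$ for which the third unramified cohomology of $G/H$ is nonzero. We also show that the classifying space of this group $H$ is not mixed Tate.

\begin{description}
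\item \textsl{2020 Mathematics Subject Classification:} 14M17, 14E08, 14M15, 11E81.
\item \textsl{Key words:} homogeneous spaces, rationality, unramified cohomology, Chow rings.
\end{description}
\end{abstract}

\section{Introduction}

Let $G$ be a connected linear algebraic group over an algebraically closed field $k$ of characteristic different from $2$, and let $H$ be a closed subgroup. When $H$ is parabolic the homogeneous space $G/H$ is a flag manifold. It is then paved by Schubert cells, whose closures form a basis of its Chow ring \cite{Ch}. From this basis Duan and Zhao \cite{DZ1} obtained a minimal presentation of the ring for every complete flag manifold, and deduced presentations for Chow rings of the groups themselves. They regard this as one case of the classical problem of describing the cohomology of all spaces $G/H$ by generators and relations \cite[Section 4]{DZ2}.

How far does the geometry behind Schubert calculus reach? The least one would ask of a variety with a calculus of this kind is an open cell, and hence rationality. For finite subgroups $H$ this fails, by the examples of Saltman \cite{Sa} and Bogomolov \cite{Bo}. For connected subgroups it is a long-standing problem \cite{Po1,CS,CZ}:

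\begin{quote}
\textsl{Is $G/H$ a rational variety whenever $G$ and $H$ are both connected?}
\end{quote}

\noindent Over $\C$ the answer is yes if $H$ is solvable or if $\dim G/H\leq 10$ \cite{CZ}. The obstruction used for finite groups is the unramified Brauer group, and it vanishes when $G$ is simply connected and $H$ is connected \cite{Bo,CS}. We answer the question in the negative by means of the next obstruction in the following series, due to Colliot-Th\'el\`ene and Ojanguren \cite{CO}.

For a field $F\supseteq k$ write $\HH^n(F)$ for the Galois cohomology group $\HH^n(F,\Z/2)$. A \textsl{valuation} will always mean a discrete valuation of rank one that is trivial on $k$. A valuation with residue field $\kappa$ gives a residue map $\partial:\HH^n(F)\rightarrow \HH^{n-1}(\kappa)$.

\head{Definition 1.1.} A class in $\HH^n(F)$ is \textsl{unramified} if its residue at every valuation of $F$ is zero. For an irreducible variety $X$ the group of unramified classes in $\HH^n(k(X))$ is denoted by $\HH^n_{\nr}(X)$.$\square$

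\bigskip

A variety is \textsl{retract rational} if the identity map of a dense open subset factors through an open subset of an affine space. Rational and stably rational varieties are retract rational, and a retract rational variety has $\HH^n_{\nr}(X)=0$ for all $n>0$ \cite[Section 2]{M1}.

Let $G_0$ be one of the simply connected groups
\begin{equation}
Spin_n\ (n\geq 9),\quad F_4,\quad E_6,\quad E_7,\quad E_8, \tag{1.1}
\end{equation}
and let $Sp_8$ be the symplectic group of $k^8$. The main result is

\head{Theorem 1.2.} \textsl{The group $G=Sp_8\times G_0^{10}$ has a connected semisimple closed subgroup $H\cong (SL_2)^{15}/(\mu_2)^4$ such that}
\begin{equation}
\HH^3_{\nr}(G/H)\neq 0. \tag{1.2}
\end{equation}
\textsl{In particular $G/H$ is not rational, not stably rational, and not retract rational.}$\square$

\bigskip

Both the subgroup and the unramified class are explicit. For $G_0=Spin_9$ the variety has dimension $351$. Over $\C$ it follows that the Chow ring of $G/H$ is not finitely generated after a suitable extension of the ground field, and that every smooth projective compactification of $G/H$ violates the integral Hodge conjecture (Corollary 6.1).

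The special case $G=GL_N$ of the question, taken up to stable equivalence, is Noether's problem for connected groups. That case is not settled here. Indeed Merkurjev \cite{M3} has proved that $\HH^3_{\nr}(GL_N/H)=0$ for all complex reductive groups $H$ of type $A$. Nevertheless a decomposition of Schubert type is impossible in this case too. A variety is called \textsl{mixed Tate} if its integral motive with compact support lies in the thick subcategory of Voevodsky's category generated by the Tate motives $\Z(j)$.

\head{Theorem 1.3.} \textsl{Let $k=\C$, let $H$ be the group in Theorem 1.2, and let $H\subset GL_N$ be any faithful representation. Then $GL_N/H$ is not mixed Tate. In particular it has no finite stratification by products of affine spaces and tori.}$\square$

\bigskip

In Totaro's language \cite[Section 8]{T} this says that the classifying space $BH$ is not mixed Tate. His examples of this phenomenon are finite groups. We are not aware of an earlier example with connected $H$ over an algebraically closed field, for either theorem.

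Section 2 collects the facts we need on quadratic forms and torsors. The subgroup $H$ and a family of cohomology classes attached to its torsors are constructed in Section 3. The residues of these classes are computed in Section 4, and their independence is proved in Section 5. Section 6 contains the proofs of the two theorems, some applications, and an account of the earlier work on which the argument draws.

\section{Quadratic forms and torsors}

All fields contain $k$. Thus $-1$ is a square, and the Witt ring $W(F)$ is an $\F_2$--algebra. Let $I^n(F)$ be the $n^{th}$ power of its fundamental ideal. For $a_1,\dots,a_n\in F^{\times}$ put
\begin{quote}
$\pf{a_1,\dots,a_n}=\langle 1,a_1\rangle\otimes\cdots\otimes\langle 1,a_n\rangle$,\qquad $(a_1,\dots,a_n)=(a_1)\cup\cdots\cup(a_n)$.
\end{quote}
We identify $\HH^1(F)$ with $F^{\times}/F^{\times 2}$, and $\HH^2(F)$ with the $2$--torsion of the Brauer group. The symbol $(a,b)$ is the class of a quaternion algebra with norm form $\pf{a,b}$. In particular this form depends only on the class $(a,b)$. Note that $(a,a)=0$.

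The following results are classical. Parts i) and ii) are due to Pfister, Arason and Merkurjev (see \cite{EKM}), part iii) is \cite[Satz 5.6]{Ar}, and part iv) is Amitsur's theorem \cite{Am}.

\head{Theorem 2.1.} \textsl{i) For $n\leq 3$ there is a homomorphism $e_n:I^n(F)\rightarrow \HH^n(F)$, natural in $F$ and zero on $I^{n+1}(F)$, with $e_n\pf{a_1,\dots,a_n}=(a_1,\dots,a_n)$. One has $\ker e_1=I^2(F)$ and $\ker e_2=I^3(F)$.}

\textsl{ii) A nonzero anisotropic form $\psi\in I^3(F)$ has dimension at least $8$. If its dimension is $8$ it is similar to a form $\pf{a,b,c}$.}

\textsl{iii) Let $F(\psi)$ be the function field of the projective quadric of an anisotropic form $\psi$. The kernel of $\HH^3(F)\rightarrow \HH^3(F(\psi))$ is zero if $\dim\psi>8$, and is generated by $(a,b,c)$ if $\psi$ is similar to $\pf{a,b,c}$.}

\textsl{iv) Let $E$ be the function field of the product of the Severi--Brauer varieties of central simple $F$--algebras $A_1,\dots,A_m$. The kernel of $\mathrm{Br}(F)\rightarrow \mathrm{Br}(E)$ is generated by the classes of $A_1,\dots,A_m$.}$\square$

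\head{Lemma 2.2.} \textsl{Given $q_1,\dots,q_m\in I^3(F)$ there is an extension $E/F$ such that every $q_i$ is zero in $W(E)$, and such that the kernel of $\HH^3(F)\rightarrow \HH^3(E)$ is spanned by $e_3(q_1),\dots,e_3(q_m)$.}

\head{Proof.} Construct a tower $F=F_0\subset F_1\subset\cdots$ as follows. If some $q_i$ is nonzero in $W(F_j)$, let $\psi$ be its anisotropic part and put $F_{j+1}=F_j(\psi)$. The sum of the dimensions of the anisotropic parts drops at each step. So the tower stops at a field $E$ over which all the $q_i$ vanish.

By Theorem 2.1 the kernel of $\HH^3(F_j)\rightarrow \HH^3(F_{j+1})$ lies in the span of the images of the $e_3(q_i)$. Hence a class in $\HH^3(F)$ that vanishes over $F_{j+1}$ differs by a combination of the $e_3(q_i)$ from one that vanishes over $F_j$. The lemma follows by induction on $j$.$\square$

\bigskip

Consider a valuation of $F$ with uniformizer $t$ and residue field $\kappa$. Besides $\partial$ it gives the \textsl{specialization} $s:\HH^n(F)\rightarrow \HH^n(\kappa)$, $s(x)=\partial((t)\cup x)$. It also gives the second residue homomorphism $\partial:W(F)\rightarrow W(\kappa)$, defined by $\partial\langle u\rangle=0$ and $\partial\langle ut\rangle=\langle\bar u\rangle$ for units $u$. The group $I^3(F)$ is generated by the forms $\pf{u_1,u_2,u_3}$ and $\pf{u_1,u_2,u_3t}$ with units $u_i$. Evaluating on these generators one finds that $\partial I^3(F)\subseteq I^2(\kappa)$, and that
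\begin{equation}
\partial\, e_3(q)=e_2(\partial q),\qquad q\in I^3(F). \tag{2.1}
\end{equation}

Let $H$ be a smooth closed subgroup of $G$. The projection $G\rightarrow G/H$ is an $H$--torsor. Taking its fibers gives the exact sequence of pointed sets \cite[I.5.4]{Se}
\begin{equation}
(G/H)(F)\longrightarrow \HH^1(F,H)\longrightarrow \HH^1(F,G). \tag{2.2}
\end{equation}
An \textsl{invariant} of $H$ is a family of maps $\theta:\HH^1(F,H)\rightarrow \HH^3(F)$ that is natural in $F$. Suppose given an $H$--torsor over a smooth irreducible variety $Y$. For $y\in Y(F)$ write $\theta(y)\in \HH^3(F)$ for the value of $\theta$ on the fiber over $y$, and write $\theta(Y)\in \HH^3(k(Y))$ for its value on the generic fiber.

\head{Lemma 2.3.} \textsl{i) The class $\theta(Y)$ has zero residue along every prime divisor of $Y$.}

\textsl{ii) If $\theta(y)\neq 0$ for some field $F$ and some $y\in Y(F)$, then $\theta(Y)\neq 0$.}

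\textsl{iii) Let $Y$ be open in a smooth irreducible projective variety $\overline{Y}$. If $\theta(Y)$ has zero residue along every prime divisor of $\overline{Y}$, then $\theta(y)$ is unramified for every $F$ and every $y\in Y(F)$.}

\head{Proof.} Let $\mathcal{H}^3$ be the Zariski sheaf associated with \'etale cohomology $\HH^3(-,\Z/2)$. By Bloch and Ogus \cite{BO} its sections on a smooth irreducible variety are exactly the classes on the function field with zero residue along all prime divisors. By Rost's compatibility theorem \cite[Part 1, Sections 11, 12]{GMS} the class $\theta(Y)$ is such a section on $Y$, and its pullback to a point $y$ is $\theta(y)$. This gives i) and ii).

In case iii) the section extends to $\overline{Y}$. If $\mathcal{O}$ is the ring of a valuation of $F$, then $y$ extends to a map $\mathrm{Spec}\,\mathcal{O}\rightarrow\overline{Y}$. So $\theta(y)$ comes from $\HH^3(\mathcal{O},\Z/2)$, and its residue is zero.$\square$

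\section{The subgroup $H$ and its invariants}

Let $V$ be the $4$--dimensional vector space over $\F_2$ with generators $\varepsilon_1,\dots,\varepsilon_5$ and the single relation $\varepsilon_1+\cdots+\varepsilon_5=0$. The set $P=V\setminus\{0\}$ consists of the five vectors $\varepsilon_i$ and the ten vectors $\varepsilon_i+\varepsilon_j$. Under symmetric difference
\begin{equation}
C=\Big\{S\subseteq P\ \Big|\ \sum_{v\in S}v=0\Big\} \tag{3.1}
\end{equation}
is a vector space of dimension $15-4=11$, the Hamming code. Let $C_0\subset C$ consist of those $S$ that contain an even number of the $\varepsilon_i$. We single out the elements of $C$ in the following table.
\begin{equation}
\begin{array}{l|l}
\hline\hline
L_{ij}\quad (1\leq i<j\leq 5) & \{\varepsilon_i,\ \varepsilon_j,\ \varepsilon_i+\varepsilon_j\}\\ \hline
L_0 & \{\varepsilon_1,\ \varepsilon_2+\varepsilon_3,\ \varepsilon_4+\varepsilon_5\}\\ \hline
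A_{\ell}\quad (0\neq\ell\in V^{\ast}) & \{v\in V\mid \ell(v)=1\}\\ \hline
P & V\setminus\{0\}\\ \hline\hline
\end{array}
\tag{3.2}
\end{equation}
The sets $A_{\ell}$ and $P$ lie in $C$ because the vectors of an affine subspace of dimension at least $2$ add up to zero.

\head{Lemma 3.1.} \textsl{The ten sets $L_{ij}$ form a basis of $C_0$, and together with $L_0$ they form a basis of $C$. Every $A_{\ell}$ lies in $C_0$, while $P\notin C_0$.}

\head{Proof.} The sets $L_0$ and $P$ contain respectively one and five of the $\varepsilon_i$. So they are not in $C_0$, and $\dim C_0=10$. The $L_{ij}$ lie in $C_0$, and they are independent since $\varepsilon_i+\varepsilon_j$ belongs to only one of them. Finally $\sum_i\ell(\varepsilon_i)=0$, that is, $A_{\ell}\in C_0$.$\square$

\bigskip

We use two homomorphisms
\begin{equation}
\sigma:(SL_2)^3\longrightarrow Sp_8,\qquad \tau:(SL_2)^3\longrightarrow Spin_9. \tag{3.3}
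\end{equation}
The first is the action on $k^2\otimes k^2\otimes k^2$. The second is the natural map $(Spin_3)^3\rightarrow Spin_9$ that covers the block diagonal inclusion $(SO_3)^3\subset SO_9$. Both have the kernel $\{z\in(\mu_2)^3\mid z_1z_2z_3=1\}$.

Let $(SL_2)^P$ be the product of fifteen copies of $SL_2$ indexed by $P$. Apply $\sigma$ to the three factors indexed by $L_0$, and $\tau$ to the three factors indexed by each $L_{ij}$, in any fixed order. \textsl{Define $H$ to be the image of the resulting homomorphism}
\begin{equation}
(SL_2)^P\longrightarrow Sp_8\times(Spin_9)^{10}. \tag{3.4}
\end{equation}
By Lemma 3.1 its kernel consists of the $z\in(\mu_2)^P$ with $\prod_{v\in S}z_v=1$ for all $S\in C$. This group is isomorphic to $(\mu_2)^4$. So $H$ is connected and semisimple, and there is a central extension
\begin{equation}
1\longrightarrow \mathrm{Hom}(C,\mu_2)\longrightarrow H\longrightarrow (PGL_2)^P\longrightarrow 1. \tag{3.5}
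\end{equation}
The standard inclusions $Spin_9\subseteq Spin_n$ and $Spin_9\subset F_4\subset E_6\subset E_7\subset E_8$ make $H$ a subgroup of $G=Sp_8\times G_0^{10}$ for every $G_0$ in (1.1).

\head{Definition 3.2.} A \textsl{quaternion system} over $F$ is an additive map $\alpha:V\rightarrow \HH^2(F)$ each of whose values is a single symbol $(a,b)$.$\square$

\head{Lemma 3.3.} \textsl{The classes of the fifteen quaternion algebras attached by (3.5) to an $H$--torsor over $F$ form a quaternion system. Every quaternion system over $F$ arises in this way.}

\head{Proof.} A torsor under $(PGL_2)^P$ is a family of quaternion algebras, with classes $\alpha(v)$, $v\in P$. The connecting map of (3.5) sends it to the element $S\mapsto\sum_{v\in S}\alpha(v)$ of $\mathrm{Hom}(C,\HH^2(F))$. The torsor lifts to $H$ if and only if this element is zero \cite[I.5.7]{Se}. With $\alpha(0)=0$, this says exactly that $\alpha$ is additive.$\square$

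\bigskip

For a quaternion system $\alpha$ let $n_v\in I^2(F)$ be the norm form of $\alpha(v)$. If $S\in C$ then $e_2(\sum_{v\in S}n_v)=\alpha(\sum_{v\in S}v)=0$. By i) of Theorem 2.1 we can therefore define
\begin{equation}
q_S=\sum_{v\in S}n_v\in I^3(F),\qquad \theta_S=e_3(q_S)\in \HH^3(F). \tag{3.6}
\end{equation}
Since $2=0$ in $W(F)$, both $q_S$ and $\theta_S$ are additive in $S\in C$. By Lemma 3.3 each $\theta_S$ is an invariant of $H$.

\head{Lemma 3.4.} \textsl{Let $G=Sp_8\times G_0^{10}$, and let $\xi$ be an $H$--torsor over $F$.}

\textsl{i) If $\xi$ is the fiber over a point of $(G/H)(F)$, then $\theta_S=0$ for all $S\in C_0$.}

\textsl{ii) If $q_{L_{ij}}=0$ for all $i<j$, then $\xi$ is the fiber over a point of $(G/H)(F)$.}

\head{Proof.} The group $PGL_2=SO_3$ acts on the matrices of trace zero. Twisting this quadratic space by the quaternion algebra $\alpha(v)$ gives the norm form on the pure quaternions, whose Witt class is $n_v+\langle 1\rangle$. Let $\xi_{ij}\in \HH^1(F,Spin_9)$ be the image of $\xi$ in the factor of (3.4) indexed by $L_{ij}$. The $9$--dimensional quadratic form associated with $\xi_{ij}$ thus has the Witt class
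\begin{equation}
q_{L_{ij}}+\langle 1\rangle, \tag{3.7}
\end{equation}
whereas the trivial torsor gives $\langle 1\rangle$.

i) By (2.2) each $\xi_{ij}$ has trivial image in $\HH^1(F,G_0)$. If $G_0=Spin_9$, then $q_{L_{ij}}=0$ by (3.7), and so $\theta_{L_{ij}}=0$.

For the other groups use the Rost invariant \cite[Section 31.B]{KMRT}, \cite[Part 2]{GMS}. On a $Spin$--torsor it is $e_3$ of the difference between the twisted and the untwisted form, so on $\xi_{ij}$ it is $\theta_{L_{ij}}$. The inclusion $Spin_9\subseteq G_0$ has Dynkin index $1$, hence preserves the Rost invariant. So again $\theta_{L_{ij}}=0$. In all cases i) now follows from Lemma 3.1.

ii) By (3.7) the image of $\xi_{ij}$ in $\HH^1(F,SO_9)$ is trivial. The spinor norm of an isotropic form is surjective, so $\xi_{ij}$ itself is trivial. Also $\HH^1(F,Sp_8)$ is trivial. Hence $\xi$ has trivial image in $\HH^1(F,G)$, and (2.2) applies.$\square$

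\section{Computing with residues}

In this section $\alpha$ is a quaternion system over a field $F$. For a valuation of $F$, with uniformizer $t$ and residue field $\kappa$, we introduce two additive maps and a subspace
\begin{equation}
\chi=\partial\circ\alpha:V\rightarrow \HH^1(\kappa),\qquad \beta=s\circ\alpha:V\rightarrow \HH^2(\kappa),\qquad V_0=\ker\chi. \tag{4.1}
\end{equation}
For $S\in C$ put
\begin{equation}
\pi_S=\sum_{v\in S}\pf{\chi(v)}\in W(\kappa). \tag{4.2}
\end{equation}
As $e_1(\pi_S)=\chi(\sum_{v\in S}v)=0$, this form lies in $I^2(\kappa)$.

\head{Lemma 4.1.} \textsl{If $v\notin V_0$ then $\beta(v)\in\chi(v)\cup \HH^1(\kappa)$. For every $S\in C$ one has}
\begin{equation}
\partial\theta_S=e_2(\pi_S)+\beta\Big(\sum_{v\in S\cap V_0}v\Big). \tag{4.3}
\end{equation}

\noindent\textbf{Proof.} Because $(x,y)=(y,x)=(xy,y)$, the symbol $\alpha(v)$ can be written as $(a,b)$ or as $(a,bt)$, where $a$ and $b$ are units. The definitions give
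\begin{center}
\begin{tabular}{l|l|l|l}
\hline\hline
$\alpha(v)$ & $\chi(v)$ & $\beta(v)$ & $\partial n_v$\\ \hline
$(a,b)$ & $0$ & $(\bar a,\bar b)$ & $0$\\
$(a,bt)$ & $(\bar a)$ & $(\bar a,\bar b)$ & $\langle\bar b,\bar a\bar b\rangle=\pf{\bar a}+\pf{\bar a,\bar b}$\\ \hline\hline
\end{tabular}
\end{center}
If $v\in V_0$, then in either row $\partial n_v=0=\pf{\chi(v)}$. If $v\notin V_0$ we are in the second row. This proves the first assertion, and shows that $\partial n_v=\pf{\chi(v)}+\bar n_v$, where $\bar n_v$ is the norm form of $\beta(v)$. Summing over $S$ we get
\begin{quote}
$\partial q_S=\pi_S+\sum_{v\in S\setminus V_0}\bar n_v$.
\end{quote}
By (2.1) it follows that $\partial\theta_S=e_2(\pi_S)+\beta(\sum_{v\in S\setminus V_0}v)$. Since $S\in C$, the sets $S\setminus V_0$ and $S\cap V_0$ have the same sum. This is (4.3).$\square$

\head{Lemma 4.2.} \textsl{i) If $\dim V_0\neq 1$, then $\partial\theta_P=0$.}

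\textsl{ii) If $V_0=\{0,v\}$ with $v\neq 0$, then $\partial\theta_P=\beta(v)=\partial\theta_{A_{\ell}}$ for every $\ell\in V^{\ast}$ with $\ell(v)=1$.}

\textsl{Consequently, if $\theta_S=0$ for all $S\in C_0$, then $\theta_P$ is unramified.}

\head{Proof.} Let $A=v_0+\mathrm{span}(u_1,\dots,u_m)$ be an affine subspace of $V$ of dimension $m\geq 3$, and let $S=A\setminus\{0\}$. Since $\pf{\chi(0)}=0$ and $|A|$ is even, the additivity of $\chi$ gives
\begin{quote}
$\pi_S=\sum_{v\in A}\langle\chi(v)\rangle=\langle\chi(v_0)\rangle\otimes\pf{\chi(u_1),\dots,\chi(u_m)}\in I^3(\kappa)$.
\end{quote}
So the term $e_2(\pi_S)$ in (4.3) vanishes for $S=P$ and for $S=A_{\ell}$.

The vectors of the subspace $V_0$ add up to zero unless $\dim V_0=1$. This proves i). In case ii) one has $P\cap V_0=A_{\ell}\cap V_0=\{v\}$, and (4.3) gives the claim.

The last assertion follows by applying i) and ii) to every valuation of $F$, because all the $A_{\ell}$ lie in $C_0$.$\square$

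\bigskip

The next lemma is needed only for Theorem 1.3.

\head{Lemma 4.3.} \textsl{For every quaternion system and every valuation, the class $\partial\theta_P\in \HH^2(\kappa)$ is unramified.}

\head{Proof.} By Lemma 4.2 we may assume that $V_0=\{0,v\}$ and $\partial\theta_P=\beta(v)$. Let $\partial'$ and $s'$ be the residue and a specialization for a valuation of $\kappa$, and suppose that $\delta=\partial'\beta(v)$ is nonzero.

The kernel $V_1$ of $\partial'\circ\chi:V\rightarrow\Z/2$ contains $V_0$ and has dimension at least $3$. For $u\in V_1\setminus V_0$ the class $\chi(u)$ is represented by a unit, and $\beta(u)$ is a multiple of it by Lemma 4.1. Hence $\partial'\beta(u)\in\{0,s'\chi(u)\}$. The same holds for $u+v$, and $\chi(u+v)=\chi(u)$. Since $\delta=\partial'\beta(u)+\partial'\beta(u+v)$ is nonzero, we obtain
\begin{quote}
$s'\chi(u)=\delta$\quad for all $u\in V_1\setminus V_0$.
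\end{quote}
Choose $u,u'\in V_1$ that are independent modulo $V_0$. Then $\delta=s'\chi(u+u')=\delta+\delta=0$, a contradiction.$\square$

\section{Independence of the classes $\theta_S$}

We first realize the case $\dim V_0=1$ of Section 4 in a generic way.

\head{Lemma 5.1.} \textsl{For every $v\in P$ there is a field $\kappa$ and a quaternion system over $\kappa(t)$ such that, at the $t$--adic valuation, $\partial\theta_S\neq 0$ for all $S\in C$ with $v\in S$.}

\head{Proof.} Let $F_0$ be the field of rational functions over $k$ in the nineteen variables $a_1,a_2,a_3,c$ and $b_u$, $u\in P$. Choose an additive map $u\mapsto a(u)$ from $V$ onto the group of square classes generated by $a_1,a_2,a_3$, with kernel $\{0,v\}$. Define symbols in $\HH^2(F_0)$ by
\begin{equation}
\beta_v=(c,b_v),\qquad \beta_u=(a(u),b_u)\quad\text{for } u\in P\setminus\{v\}. \tag{5.1}
\end{equation}
For $T\in C$ put $\beta_T=\sum_{u\in T}\beta_u$. Let $\kappa$ be the function field of a product of Severi--Brauer varieties over $F_0$, one for each class $\beta_T$. Then $F_0$ is algebraically closed in $\kappa$, and by iv) of Theorem 2.1
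\begin{equation}
\ker\big(\HH^2(F_0)\rightarrow \HH^2(\kappa)\big)=\{\beta_T\mid T\in C\}. \tag{5.2}
\end{equation}
In particular $u\mapsto\beta_u$, with $\beta_0=0$, is additive over $\kappa$. Therefore
\begin{quote}
$\alpha(u)=\beta_u+(a(u),t)$
\end{quote}
is an additive map $V\rightarrow \HH^2(\kappa(t))$. Its value at $v$ is $(c,b_v)$, and its value at any other $u\in P$ is $(a(u),b_ut)$. So $\alpha$ is a quaternion system. At the $t$--adic valuation the data (4.1) are
\begin{quote}
$\chi(u)=a(u)$,\qquad $\beta(u)=\beta_u$,\qquad $V_0=\{0,v\}$.
\end{quote}

Let $S\in C$ contain $v$. The class $e_2(\pi_S)$ is the image of a class $\gamma\in \HH^2(k(a_1,a_2,a_3))$. By (4.3) the residue $\partial\theta_S$ is the image of $\gamma+\beta_v$ in $\HH^2(\kappa)$. If it were zero, (5.2) would give
\begin{equation}
\gamma+\beta_v=\beta_T\quad\text{in } \HH^2(F_0),\quad\text{for some } T\in C. \tag{5.3}
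\end{equation}
For each $u\in P$, the residue of $\beta_u$ along $b_u=0$ is nonzero, while those of $\gamma$ and of the other symbols in (5.1) are zero. So (5.3) forces $T=\{v\}$. This is impossible, because $\{v\}\notin C$.$\square$

\head{Theorem 5.2.} \textsl{There is a field $E$ and an $H$--torsor over $E$ for which $q_{L_{ij}}=0$ for all $i<j$, and $\theta_P\neq 0$.}

\head{Proof.} Embed $H$ in some $GL_N$, and put $U=GL_N/H$ and $F=k(U)$. By (2.2), Hilbert's Theorem 90 and Lemma 3.3, every quaternion system over every field comes from a point of $U$. Lemma 5.1 and ii) of Lemma 2.3 then show that $\theta_S(U)\neq 0$ for every nonempty $S\in C$. That is,
\begin{equation}
C\longrightarrow \HH^3(F),\quad S\longmapsto\theta_S(U),\quad\text{is injective}. \tag{5.4}
\end{equation}

Apply Lemma 2.2 to the ten forms $q_{L_{ij}}$ of the generic torsor over $F$. They vanish over the resulting field $E$. By Lemma 3.1 the kernel of $\HH^3(F)\rightarrow \HH^3(E)$ is $\{\theta_S(U)\mid S\in C_0\}$. As $P\notin C_0$, it follows from (5.4) that $\theta_P(U)$ is not in this kernel. So the generic torsor, extended to $E$, has the required properties.$\square$

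\section{Proofs of Theorems 1.2 and 1.3}

\noindent\textbf{Proof of Theorem 1.2.} Let $H\subset G$ be the subgroup defined by (3.4), and put $X=G/H$. Consider the class $\theta_P(X)\in \HH^3(k(X))$ given by the torsor $G\rightarrow X$.

By i) of Lemma 3.4, applied to the generic point, $\theta_S(X)=0$ for all $S\in C_0$. Hence $\theta_P(X)$ is unramified by Lemma 4.2.

By ii) of Lemma 3.4 the torsor of Theorem 5.2 is the fiber over a point $x\in X(E)$. So $\theta_P(x)\neq 0$, and ii) of Lemma 2.3 gives $\theta_P(X)\neq 0$. This proves (1.2).$\square$

\head{Proof of Theorem 1.3.} Put $U=GL_N/H$ and $n=\dim U$. Choose a smooth projective compactification $\overline{U}$ whose boundary $\bigcup D_i$ is a divisor with simple normal crossings. Let $D^{(m)}$ be the disjoint union of the $m$--fold intersections of the $D_i$.

There is an exact functor from Voevodsky's category of geometric motives to the bounded homotopy category of Chow motives, called the weight complex, which is the identity on Chow motives. It sends the motive with compact support of $U$ to the complex
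\begin{equation}
\cdots\longrightarrow M(D^{(2)})\longrightarrow M(D^{(1)})\longrightarrow M(\overline{U}), \tag{6.1}
\end{equation}
whose maps are alternating sums of inclusions \cite{GS,Bon}. For a smooth projective variety $Y$ put
\begin{quote}
$\Phi(Y)=\HH_{2n-4}(Y,\Z/2)\,/\,(\text{classes of algebraic cycles of dimension } n-2)$.
\end{quote}
This defines an additive functor on Chow motives that vanishes on Tate motives. The motives whose weight complex is made acyclic by $\Phi$ form a thick subcategory containing all $\Z(j)$. So if $U$ were mixed Tate, $\Phi$ would carry (6.1) to an exact sequence. As $\Phi(D^{(2)})=0$, the Gysin map
\begin{equation}
\bigoplus_i \HH^2(D_i,\Z/2)/\mathrm{Pic}(D_i)\longrightarrow \HH^4(\overline{U},\Z/2)/CH^2(\overline{U}) \tag{6.2}
\end{equation}
would be injective. Here the quotients are taken by the images of the cycle maps. By the Kummer sequence and purity, the $i^{th}$ summand on the left is $\mathrm{Br}(D_i)[2]=\HH^2_{\nr}(D_i)$.

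Let $r_i$ be the residue of $\theta_P(U)$ along $D_i$. By Lemma 4.3 it lies in $\HH^2_{\nr}(D_i)$. The $r_i$ are not all zero. Otherwise i) and iii) of Lemma 2.3 would make $\theta_P$ unramified for every quaternion system, contrary to Lemma 5.1. It remains to show that $(r_i)$ lies in the kernel of (6.2).

Lift $r_i$ to $\tilde r_i\in \HH^2(D_i,\Z/2)$, and let $z\in \HH^4(\overline{U},\Z/2)$ be the sum of the Gysin images of these lifts. Represent $\theta_P(U)$ by a cohomology class on a dense open set $U'\subseteq U$. By i) of Lemma 2.3 we can remove from $\overline{U}$ a closed subset $Z$ of codimension at least $2$ so that

a) the complement of $U'$ in $\overline{U}\setminus Z$ is a smooth divisor;

b) the residue of our class is $\tilde r_i$ on $D_i\setminus Z$, and is zero on the other components of this divisor.

\noindent The exactness of the Gysin sequence shows that $z$ vanishes on $\overline{U}\setminus Z$. A class of degree $4$ supported in codimension $2$ is algebraic. Hence (6.2) is not injective, and $U$ is not mixed Tate. The last assertion of the theorem follows from the localization triangles of a stratification.$\square$

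\bigskip

For a flag manifold the Schubert classes span the integral cohomology, and they span the Chow ring over every extension of the ground field. Theorem 1.2 shows how badly such statements can fail for other connected stabilizers.

\head{Corollary 6.1.} \textsl{Let $k=\C$, and let $X=G/H$ be as in Theorem 1.2.}

\textsl{i) If $B\subset G$ is a Borel subgroup, the field of $H$--invariant rational functions on the flag manifold $G/B$ is not retract rational.}

\textsl{ii) Every smooth projective compactification $\overline{X}$ of $X$ carries an integral Hodge class of degree $4$ that is not algebraic.}

\textsl{iii) There is a field $K\supset\C$ for which the Chow ring $CH^{\ast}(X_K)$ is not finitely generated.}

\head{Proof.} i) The field in question is $\C(H\backslash G)^B$. Since $B$ is connected and solvable, $\C(H\backslash G)\cong\C(X)$ is purely transcendental over it \cite{Po2}. Unramified cohomology is unchanged by such extensions \cite{CO}.

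ii) The variety $\overline{X}$ is unirational. By Colliot-Th\'el\`ene and Voisin \cite{CV}, its group of integral Hodge classes of degree $4$ modulo algebraic classes is then isomorphic to $\HH^3_{\nr}(X,\mathbb{Q}/\Z)$. By the Merkurjev--Suslin theorem this group contains $\HH^3_{\nr}(X)$.

iii) We follow Totaro \cite[Section 2]{T}. Suppose that $CH^{\ast}(X)\rightarrow CH^{\ast}(X_{\C(Y)})$ is onto for all irreducible varieties $Y$. By localization and induction on dimension, $CH^{\ast}(X\times\overline{X})$ is then spanned by external products. Apply this to the graph of $X\subset\overline{X}$, and restrict to the generic point of the first factor. It follows that the generic point of $X$ is equivalent in $CH_0(\overline{X}_{\C(X)})$ to a zero--cycle defined over $\C$. Unramified classes pair with zero--cycles modulo rational equivalence \cite[Section 2]{M1}. So $\theta_P(X)$ comes from $\HH^3(\C)=0$, a contradiction.

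Thus there is a smooth irreducible $Y$ and a class $z\in CH^{\ast}(X_{\C(Y)})$ that does not come from $CH^{\ast}(X)$. Let $K$ be the union of the fields $\C(Y^m)$, and let $z_m$ be the copy of $z$ given by the $m^{th}$ factor. If $CH^{\ast}(X_K)$ were finitely generated, all its elements would come from one field $\C(Y^m)$. Then, over a dense open subset of some $Y^l$ with $l>m$, the class $z_{m+1}$ would equal a class pulled back from $X\times Y^m$. Restrict this equality to a general slice on which only the coordinate of index $m+1$ varies. We find that $z$ comes from $CH^{\ast}(X)$, again a contradiction.$\square$

\head{Remark 6.2.} The groups $G_0$ in (1.1) cannot be replaced by groups of type $A$ or $C$. In the presentation of Duan and Zhao \cite[Theorem 1.2 and Corollary 6.1]{DZ1} these are exactly the two types that need no generator besides the fundamental weights, and all their torsors over fields are trivial. If $G$ is a product of groups $SL_n$ and $Sp_{2n}$, both $G/H$ and $GL_N/H$ are therefore stably birational to $(G\times GL_N)/H$. Over $\C$ and for $H$ of type $A$, one then has $\HH^3_{\nr}(G/H)=0$ by \cite{M3}.

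On the other hand, the factor $Sp_8$ may be replaced by any connected linear algebraic group that contains it, since Lemma 3.4 is not affected. For example $Sp_8\subset SL_8\subset E_8$, and so $(E_8)^{11}/H$ is not retract rational.$\square$

\head{Remark 6.3.} The closest earlier work is that of Merkurjev \cite{M2,M3}. The invariants (3.6) belong to his description of the degree $3$ invariants of families of central simple algebras with linear relations, and he showed that the nonzero ones are ramified. Lemma 5.1 and (5.4) give a direct proof of the case we need. Sums of norm forms over a group of quaternion classes were also studied by Sivatski \cite{Si} and by Chapman, Gilat and Vishne \cite{CGV}, in connection with common slots.

The idea of making a class unramified by splitting other classes, with Arason's theorem controlling the kernel, is due to Colliot-Th\'el\`ene and Ojanguren \cite{CO} and was developed by Peyre \cite{Pe}. Two things are added here. The first is the pattern of residues in Lemma 4.2. The second is Lemma 3.4, which shows that the required splitting is carried out by a homogeneous space with connected stabilizer.$\square$

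\end{document}
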